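\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}{Condition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{Curved Kakeya sets in $\R^3$ generically have full dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that curved Kakeya sets in $\R^3$ have Hausdorff dimension $3$ for an
open dense class of H\"ormander-type families. The class includes the phase
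functions for which Nadjimzadah obtained the bound $2.348\ldots$. The same
conclusion holds under Bourgain's condition. For real analytic families we find
a necessary and sufficient condition for full dimension. The proof applies the
Wang--Zahl theorem inside longer and longer curved slabs, and uses Zahl's
estimate for plane curves to exclude the two kinds of curvature that could stop
this process.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Curved Kakeya in $\R^3$ at full dimension}

The wave packets of a H\"ormander-type oscillatory integral operator travel
along curves, and Bourgain \cite{B} found that these curves can pack much more
tightly than lines; see also Wisewell \cite{Wi}. We use the framework of
\cite{GGNSZ,N3}. Let $\cP\subset\R^2\times\R^2$ be a product of closed discs,
$I_0$ a compact interval, and $X$ a smooth $\R^2$-valued map on a neighborhood
of $\cP\times I_0$. A parameter $p=(\xi,v)$ defines the curve
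$\ell_p(t)=(X(p,t),t)$, $t\in I_0$, with \emph{direction} $\xi$. We always
assume H\"ormander's conditions
\[
 \det\nabla_vX\ne0,\qquad \det\partial_t\Psi\neq0,\qquad
 \text{where }\Psi=(\nabla_vX)^{-1}\nabla_\xi X .
\]
A H\"ormander phase function $\phi(x,t,\xi)$ gives such a family near the
origin through the equation $\nabla_\xi\phi(X,t,\xi)=v$, and then
$\Psi=-\nabla_\xi^2\phi$. A \emph{Kakeya set} is a compact set containing a
curve in every direction, and $d_{\rm set}(X)$ is the infimum of the Hausdorff
dimensions of Kakeya sets.

For lines, $d_{\rm set}=3$ by the theorem of Wang and Zahl \cite{WZ}, while
Bourgain's examples have $d_{\rm set}=2$. Guo, Liu and Xi \cite{GLX} proved
$d_{\rm set}\ge2+1/7$ for an open dense set of phases. Nadjimzadah \cite{N1}
proved $d_{\rm set}\ge(13-\sqrt{13})/4=2.348\ldots$ for the
translation-invariant phases $\phi=\langle x,\xi\rangle+\psi(t,\xi)$ such that
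\[
 \nabla_\xi^2\psi(t,0)=\nabla^2_\xi\psi(0,0)+tA+t^2B+t^3C+O(t^4),
 \qquad A=\operatorname{diag}(1,-1),
\]
and
\begin{equation}\label{open}
 |B_{12}(B_{22}-B_{11})+C_{12}|>\tfrac12|B_{22}^2-B_{11}^2+C_{11}+C_{22}|.
\end{equation}
Full dimension is conjectured under \emph{Bourgain's condition}, which asks that
$\partial_t^2\Psi$ be everywhere a scalar multiple of $\partial_t\Psi$. There
the general bound was $7/3$ (see \cite{GWZ,GGNSZ}), with full dimension known
for sticky sets \cite{N2} and for families that can be straightened
\cite{GaLX,GGNSZ}. More recently, Nadjimzadah \cite{N3} showed that the linear
Kakeya conjecture in all dimensions, which would follow from the result
announced in \cite{O1}, gives $d_{\rm set}=3$ for a dense set of families
that are polynomial in $t$. He suggested that this should hold on an
\emph{open} dense set. We prove that it does in $\R^3$, without any
higher-dimensional input.

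For $e_1,e_2\in\R^4$ put
\[
 \Jac_p(e_1,e_2;t)=\det\big(\nabla_pX(p,t)e_1,\ \nabla_pX(p,t)e_2\big).
\]
We say that $X$ has \emph{finite type} at $(p,t)$ if $\Jac_p(e_1,e_2;\cdot)$
vanishes to at most finite order at $t$ whenever $e_1,e_2$ are linearly
independent. It has finite type if this holds at every point. Below,
$|\ell\cap E|$ is the measure of $\{t:\ell(t)\in E\}$.

\begin{theorem}[Main Theorem on curved Kakeya]\label{main}
Suppose that $X$ has finite type or satisfies Bourgain's condition. Then
\[
 d_{\rm set}(X)=3.
\]
Moreover, for every $\epsilon>0$ there are $M,\delta_0>0$ with the following
property. If $\delta\le\delta_0$, the directions of $L\subset\cP$ are
$\delta$-separated, $E$ is a union of $\delta$-cubes, and
$|\ell_p\cap E|\ge\lambda\in(0,1]$ for all $p\in L$, then
\begin{equation}\label{est}
 |E|\ge\delta^\epsilon\lambda^M(\delta^2\#L).
\end{equation}
The families of finite type are open and dense in the $C^\infty$ topology.
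Finite type near the origin holds for an open dense set of phases, for an open
dense set of translation-invariant phases, and for every phase satisfying
\eqref{open}.
\end{theorem}

The estimate in \cite{N1} has $\delta^{0.651\ldots}(\delta^2\#L)^{3/4}$ in place
of $\delta^2\#L$. The powers of $\delta$ and $\#L$ in \eqref{est} are optimal.
We do not obtain an optimal power of $\lambda$, so we make no claim about sharp
maximal function bounds.

\subsection{The Kakeya estimate for incompressible curves}

Theorem \ref{main} comes from an estimate whose hypothesis concerns only the
linearization of the family along each curve. Let $\cM\subset\R^4$ be a smooth
submanifold, possibly open, and let $p\in\cM\cap\cP$.

\begin{condition}[Incompressibility]\label{cond}
The point $p$ is $(\mathfrak c,N)$-incompressible relative to $\cM$ if, for all
intervals $I\subset I_0$ and all $e_1,e_2\in T_p\cM$,
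\[
 \sup_{t\in I}|\Jac_p(e_1,e_2;t)|\ge\mathfrak c|I|^N|\det(d\xi\,e_1,d\xi\,e_2)|.
\]
\end{condition}

Bounds of this kind underlie the polynomial Wolff axioms in \cite{GWZ,DGGZ}.

\begin{theorem}[Incompressible Kakeya]\label{inc}
Fix $\mathfrak c>0$, $N\ge1$ and a compact set $\mathcal K\subset\cM\cap\cP$.
Then \eqref{est} holds for all $L\subset\mathcal K$ as in Theorem \ref{main}
whose points are $(\mathfrak c,N)$-incompressible relative to $\cM$. The
constants $M,\delta_0$ depend only on $\epsilon,X,\cM,\mathcal K,\mathfrak c,N$.
\end{theorem}

For analytic families this accounts for every case of full dimension. Call $p$
\emph{compressible} relative to $\cM$ if $\sup_{I_0}|\Jac_p(e_1,e_2;\cdot)|$ can
be made arbitrarily small by vectors $e_1,e_2\in T_p\cM$ with
$\det(d\xi\,e_1,d\xi\,e_2)=1$. Call $\cM$ compressible if all its points are.

\begin{theorem}[Dichotomy for analytic families]\label{dich}
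Let $X$ be real analytic.
\begin{enumerate}
\item If $\cP$ contains no nonempty compressible analytic submanifold, then any
set containing curves in a set of directions of positive outer measure has
Hausdorff dimension $3$.
\item Otherwise, some compact set of Hausdorff dimension at most $17/6$ contains
a curve in every direction of a nonempty open set.
\end{enumerate}
\end{theorem}

For an analytic translation-invariant phase, the second case occurs exactly when
$\inf_{W\in\R^{2\times2}}\sup_t|\det(W-\nabla^2_\xi\psi(t,\xi))|=0$ on a
nonempty open set of $\xi$. We do not claim that $17/6$ is sharp. For other
results on compression, see the characterization of dimension $2$ in
\cite{GGNSZ} and Du's example of dimension $5/2$ in \cite{Du}.

\subsection{Sketch of the proof of Theorem \ref{inc}}

Volume can be lost only at a pair $(a,b)$ for which the curves cross at angle
$\delta^b$ while their union is sparse at scale $\delta^a$. Fix such a pair. Over
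a short enough time $\delta^\tau$ the curves look like lines, and the Wang--Zahl
theorem sorts them into disjoint slabs of dimensions
$\delta^a\times\delta^{b+\tau}\times\delta^\tau$. We lengthen these slabs step
by step, keeping $a$ and $b$ fixed.

In coordinates adapted to a slab, the curves approximately solve
\[
 Y''=0,\qquad Z''=g(T,Y,Y').
\]
If $g$ can be removed by bending the slab, the Wang--Zahl theorem applies again
on a longer time interval. There are two obstructions to removing $g$, with
models $Z''=Y$ and $Z''=(Y')^3$. Either one produces many different surfaces
through a typical point, each of them filled by $E$. By Zahl's theorem on plane
curves, this contradicts sparseness. So the slabs grow to nearly unit length.
Condition \ref{cond} enters only now: it confines the directions in one slab to
a neighborhood of a curve, so there must be many slabs.

Several ingredients come from earlier work. Grouping tubes by containers of
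maximal density is from \cite{WZ,GuWZ}. Grains go back to \cite{KLT}, and plane
curve estimates were used to control them in \cite{KWZ,N1}. The two obstructions
are linearized forms of the Weyl and Douglas curvatures, which \cite{GGNSZ}
brought into this subject. For entropy across scales see \cite{HS}, and for
Lipschitz branching functions on phase space see \cite{CPZ}. The preprint
\cite{O2} on lines in $\R^4$ also combines entropy with the three-dimensional
theorem.

\subsection{Outline of the article}

Section \ref{s2} sets up the entropy formalism and reduces Theorem \ref{inc} to
a statement about one pair $(a,b)$. Section \ref{s3} puts the two external
theorems in entropy form, and Section \ref{s4} constructs slabs. Theorems
\ref{inc}, \ref{main} and \ref{dich} are proved in Sections \ref{s5}, \ref{s6}
and \ref{s7}.

\section{Notation, Discretization, and Uniformization}\label{s2}

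\subsection{Asymptotic notation}

Suppose that Theorem \ref{inc} fails for some $\epsilon$. Then there are
counterexamples along a sequence $\delta\to0$ with $M\to\infty$. Since
$|E|\ge\delta^3$, they have $\lambda=\delta^{o(1)}$. We write $A\la B$ or
$A=O^*(B)$ if $|A|\le\delta^{-o(1)}B$ along the sequence, uniformly in all other
data, and $A\approx B$ if $A\la B\la A$. We pass to subsequences freely. It
suffices to prove $|E|\ga\delta^2\#L$.

Write $x=(y,z)=X(p,t)$. After restricting to one of boundedly many pieces of
$\cP\times I_0$, H\"ormander's conditions show that any two curves satisfy, at
any time,
\begin{equation}\label{bilip}
 |p-p'|\sim|x-x'|+|\dot x-\dot x'|\sim|x-x'|+|\xi-\xi'|,
\end{equation}
and that the curves solve a smooth equation $\ddot x=G(t,x,\dot x)$. We extend
$G=(G_1,G_2)$ to a compactly supported smooth map. By \eqref{bilip}, curves with
$|\xi-\xi'|\la\delta^b$ that come within $O^*(\delta^{b+\tau})$ of each other
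stay that close for time $\delta^\tau$.

\subsection{Entropy}

Let $\Omega$ be the set of $(p,t)\in L\times(\delta\mathbb Z\cap I_0)$ with
$\ell_p(t)$ within $O(\delta)$ of $E$. Then $\#\Omega\approx\delta^{-1}\#L$. A
\emph{refinement} is a subset of cardinality $\approx\#\Omega$; we keep the name
$\Omega$ for it. A \emph{variable} $V$ is a function on $\Omega$. It is
\emph{regular}, with entropy $H(V)$, if it takes $\la\delta^{-H(V)}$ values,
each on $\la\delta^{H(V)}\#\Omega$ points.

Dyadic pigeonholing makes any variable regular on a refinement, and a diagonal
argument does the same for countably many. Both defining bounds survive
refinement, so \emph{an entropy never changes once it is defined}. Whenever we
write an entropy, we first make the tuple in question regular. Since $H(V)$ is
the limit of the Shannon entropy of $V$ divided by $\log(1/\delta)$, the
quantities $H(V'|V)=H(V,V')-H(V)$ obey the usual rules. We say that $V$
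\emph{determines} $V'$ if $H(V'|V)=0$. This holds, for instance, if each value
of $V$ occurs with $\la1$ values of $V'$.

Given finitely many regular variables, repeatedly deleting small fibers yields a
refinement on which every fiber of each $V$ has size
$\approx\delta^{H(V)}\#\Omega$. We call this \emph{pruning}. After pruning $V$
and $(V,V')$, each value of $V$ occurs with $\approx\delta^{-H(V'|V)}$ values of
$V'$.

Let $[s]_a$ be the grid cube of side $\delta^a$ containing $s$. For a polynomial
$f$ of bounded degree on a given interval or box, $[f]_a$ is a nearest element
of a fixed maximal $\delta^a$-separated set of such polynomials in the sup norm.

The size of $\Omega$ gives $H(t|p)=1$. So $t$ is independent of $p$, and
\begin{equation}\label{indep}
 H(V'|V,t)=H(V'|V,[t]_\tau)\quad\text{if $(p,[t]_\tau)$ determines $V,V'$.}
\end{equation}

We also use the space $\Omega^k_\tau$ of tuples $(p,t_0,\dots,t_{k-1})$ with all
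$(p,t_i)\in\Omega$ and all $[t_i]_\tau$ equal. By H\"older's inequality it has
$\approx\delta^{(k-1)(\tau-1)}\#\Omega$ elements. Hence regular variables on
$\Omega$ pull back under each projection with the same entropy, and refinements
of $\Omega^k_\tau$ project to refinements of $\Omega$. Each $t_i$ has entropy
$1-\tau$ given the other entries, so \eqref{indep} also holds with those entries
in the role of $p$.

\subsection{The branching function}

For $a,b\in[0,1]$ and $c\le a$ define
\[
 F(a,b)=H([x]_a,[\xi]_b\,|\,t),\qquad
 \Theta_b(c,a)=2(a-c)-F(a,b)+F(c,b).
\]
Here and in Definition \ref{good} we regularize for rational parameters; this
gives regularity for all real parameters by comparison with nearby rationals.
The function $F$ is nondecreasing and $2$-Lipschitz in each variable. Since
$\Theta_b(c,a)=2(a-c)-H([x]_a|[x]_c,[\xi]_b,t)$, the quantity $\Theta_b(c,a)$ is
nonnegative, additive in the interval $[c,a]$, and nondecreasing in $b$. We have
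$|E|\ga\delta^{2-F(1,0)}$ and $\#L\approx\delta^{-H([\xi]_1)}$, so our goal is
\begin{equation}\label{goal}
 F(1,0)\ge H([\xi]_1).
\end{equation}
Let $b_1$ be the largest number with $F(1,b_1)=F(1,0)$.

\begin{definition}\label{good}
A number $a$ is \emph{thin} if $\Theta_{b_1}(c,a)>0$ for all $c<a$. A number $b$
is \emph{broad} if $H([\dot y]_{b'}\,|\,[x]_1,[\xi]_b,t)>0$ for all $b'>b$. A
pair with $b_1<b<a<1$ is \emph{good} if, possibly after exchanging $y$ and $z$:
\begin{itemize}
\item $a$ is thin and is a density point of the thin numbers;
\item $b$ is broad and is a limit from the right of broad numbers;
\item $F$ is differentiable at $(a,b)$, and $\partial_aF(a,b)<2$.
\end{itemize}
\end{definition}

\begin{proposition}\label{key}
If $(a,b)$ is good, then $F(a,b)\ge H([\xi]_a)$.
\end{proposition}

\begin{proof}[Proposition \ref{key} implies Theorem \ref{inc}]
Let $a_1$ be the least number in $[b_1,1]$ with $\Theta_{b_1}(a_1,1)=0$. We
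claim that $F(a_1,b_1)\ge H([\xi]_{a_1})$. This is clear if $a_1=b_1$.

Otherwise, the set of $a$ with $\partial_aF(a,b_1)<2$ has positive measure in
every left neighborhood of $a_1$, and these $a$ are thin. The set of $b$ with
$\partial_bF(1,b)>0$ has positive measure in every right neighborhood of $b_1$.
By \eqref{bilip}, each such $b$ is broad for $y$ or for $z$. All but countably
many points of a subset of $\R$ are limits of that subset from the right. By the
theorems of Lebesgue and Rademacher and the monotonicity of $\Theta_b$ in $b$,
almost every such pair with $b<a$ is good. The claim follows by continuity. Thus
\[
 F(1,0)=F(a_1,b_1)+2(1-a_1)\ge H([\xi]_{a_1})+2(1-a_1)\ge H([\xi]_1),
\]
which is \eqref{goal}.
\end{proof}

\section{Main Tools in the Proof of Theorem \ref{inc}}\label{s3}

\subsection{Two union estimates}

In both statements, $\epsilon>0$ is arbitrary, $\eta$ is sufficiently small, and
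all sets are measurable.

\begin{theorem}[Wang--Zahl {\cite[Corollary 1.10]{WZ}}; see also \cite{GuWZ}]\label{WZthm}
Let $\mathbb T$ be a set of $\eta$-tubes in the unit ball of $\R^3$ such that
every convex set $K$ contains at most $m|K|\eta^{-2}$ of them. If we choose from
each tube a subset of relative measure at least $\lambda$, then the union of
these subsets has measure at least
$\eta^\epsilon\lambda^{M(\epsilon)}m^{-1}\eta^2\#\mathbb T$.
\end{theorem}

\begin{theorem}[Zahl {\cite[Section 1.4]{Z}}]\label{Zthm}
Let $\mathcal F$ be a set of polynomials of degree at most $d$, bounded by $1$
on $[0,1]$, with at most $mr/\eta$ members in any sup norm ball of radius
$r\ge\eta$. If we choose from the $\eta$-neighborhood of each graph a subset of
area at least $\lambda\eta$, then the union of these subsets has area at least
$\eta^\epsilon\lambda^{d+1}m^{-1}\eta\#\mathcal F$.
\end{theorem}

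In \cite{Z} this appears for $m=1$, as an $L^{(d+1)/d}$ bound for families that
forbid $d$-th order tangency. The form above follows by H\"older's inequality
and random sampling.

\begin{lemma}[Entropy forms]\label{fac}
Let $V$ be a variable.
\begin{enumerate}
\item[(a)] Let $J$ be an interval of length $\delta^\omega$ depending on $V$,
where $0<\omega\le a$. Let $s\in J$ and $f$ be variables, with $f$ a polynomial
of degree at most $d$ and $|f|,|f'|\la1$ on $J$. Put $q=[(s,f(s))]_a$. If
$H([s]_a|V,[f]_a)\ge a-\omega-\iota$ with $\iota\ge0$, then for some $c\in[0,a]$,
\begin{gather*}
 H(q|V)\ge H([f]_c|V)+(a-\omega)+(a-c)-(d+1)\iota,\\
 H([f]_c|q,V)\le(d+1)\iota .
\end{gather*}
\item[(b)] Let $T\in[0,1]$ and $\Lambda$ be variables, with
$\Lambda:[0,1]\to\R^2$ affine with coefficients $O^*(1)$. Put
$q=[(T,\Lambda(T))]_n$, where $n>0$, and suppose $H([T]_n|V,[\Lambda]_n)=n$.
Then, after refinement, there is a convex set $K$, depending on
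$(V,[\Lambda]_n)$ and containing the $\delta^n$-neighborhood of the graph of
$\Lambda$, such that for some $k$
\[
 \operatorname{diam}K\la1,\quad|K|\approx\delta^k,\quad
 H(K|q,V)=0,\quad H(q|K,V)=3n-k .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), call $\mathbf T=[f]_a$ a tube. Call a sup norm ball of radius
$\delta^c\ge\delta^a$ a container, with weight $\delta^{\omega+c-2a}$. In (b),
the tube $\mathbf T$ is a neighborhood of width $\approx\delta^n$ of the graph
of $[\Lambda]_n$. The containers are convex hulls $K$ of sets of tubes, with
weight $\delta^{-3n}|K|$. Set $\iota=0$ in (b). In both cases, the number of
cubes $q$ arising from the tubes in a container is $\la$ its weight.

Rescale $J$ to unit length in (a), and dilate by $\delta^{o(1)}$ where
necessary. Theorems \ref{WZthm} and \ref{Zthm} then say the following. Suppose
that the number of members of a family $\mathbb T$ in each container is at most
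$\Delta$ times its weight. If we select a fraction $\ga\delta^\iota$ of the
cubes of each member, then at least
$\delta^{(d+1)\iota+o(1)}\Delta^{-1}\#\mathbb T$ different cubes are selected.

Prune, so that each value of $V$ has $\approx\delta^{-H(\mathbf T|V)}$ tubes.
For each value, choose a container that maximizes, up to a factor $2$, the ratio
of the number of its tubes to its weight. Assign these tubes to it, remove them,
and repeat. Let $K$ be the container assigned to $\mathbf T$. Refine so that its
ratio is $\approx\delta^{-h}$ and its weight is $\approx\delta^{-w}$. Each
retained container was assigned $\approx\delta^{-h-w}$ tubes, so
\[
 H(K|V)\le H(\mathbf T|V)-h-w .
\]
All retained tubes were present when the first retained container was chosen.
So they satisfy the hypothesis of the previous paragraph with
$\Delta\approx\delta^{-h}$. Pruning again, we obtain
\[
 H(q|V)\ge H(\mathbf T|V)-h-(d+1)\iota\ge H(K|V)+w-(d+1)\iota .
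\]
In (a), $K$ determines $[f]_c$, and $H(q|[f]_c,V)\le w$. In (b),
$H(q|K,V)\le w=3n-k$. The assertions follow by the chain rule.
\end{proof}

\subsection{Filling and rigidity}

We draw two consequences from Lemma \ref{fac}(a). The first says that crossing
curves fill out the $y$ direction.

\begin{lemma}[Filling]\label{fill}
Let $0<\tau\le a\le1$.
\begin{enumerate}
\item[(a)] Suppose that $b$ is broad and $b+\tau\le a$. If $V$ is determined by
$(p,[t]_\tau)$ and also by $([x]_a,[\xi]_b,t)$, then
$H([y]_a|V,t)\ge a-b-\tau$.
\item[(b)] On $\Omega^2_\tau$, if $V$ is determined by $(p,t_0)$, then
\[H([y(t_1)]_a|V,t_0,t_1)\ge H([y(t_0)]_a|V,t_0).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be a Taylor polynomial of $y(\cdot)$ on the time interval of length
$\delta^\tau$, of degree high enough that the error is $O(\delta^{10})$.

For (a), apply Lemma \ref{fac}(a) with $s=t$ and $\iota=0$, conditioning on
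$(V,[t]_\tau)$. By \eqref{indep}, $H([y]_a|V,t)\ge a-c$. Also
$([x]_a,[\xi]_b,t)$ determines $[f]_c$, and hence $[\dot y]_{c-\tau}$. Since $b$
is broad, $c\le b+\tau$.

For (b), take $s=t_1$ and condition on $(V,t_0)$. The left side is at least
$H([f]_c|V,t_0)+a-c$. This is at least the right side, because $[f]_c$ and $t_0$
determine $[y(t_0)]_c$.
\end{proof}

The second says that a sparse horizontal slice has few filled curves through a
typical point.

\begin{lemma}[Rigidity]\label{rigid}
Let $0<\omega\le a\le1$. Suppose that $V_0$ determines $t$, $[\xi]_b$,
$J=[y]_\omega$, and a polynomial $f$ of degree at most $d$ with $|f|,|f'|\la1$
on $J$. Suppose that $|z-f(y)|\la\delta^a$ and
$H([y]_a|V_0)\ge a-\omega-\iota$. Then for some $c\in[\omega,a]$,
\[
 \Theta_b(c,a)\le(d+1)\iota,\qquad H([f]_c\,|\,[x]_a,[\xi]_b,t)\le(d+1)\iota .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{fac}(a) with $s=y$ and $V=(t,[\xi]_b,[x]_\omega)$. Since $V$
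determines $[f]_\omega$, we may take $c\ge\omega$. This gives the second
inequality, and
\[
 H([x]_a|V)\ge H([f]_c|V)+2a-\omega-c-(d+1)\iota .
\]
Subtracting $H([x]_c|V)\le H([f]_c|V)+c-\omega$ gives the first.
\end{proof}

\section{Slab Structure}\label{s4}

In Sections \ref{s4} and \ref{s5} we fix a good pair $(a,b)$ and a small
$\tau_*>0$. We consider only
\[
 \tau_*/2\le\tau\le\tau_0:=\tfrac23(a-b),
\]
and write $\omega=b+\tau$. Note that $a-\omega\ge(a-b)/3$. Put
$\mu=\min(b,\tau_*/4)$ and $d=\lceil10/\mu\rceil$. On a box with sides
$O^*(\delta^\mu)$, a function whose derivatives are all $O^*(1)$ agrees with its
Taylor polynomial of degree $d$ up to $O^*(\delta^{10})$. We identify the two,
since this error is negligible in every estimate below.

The constants $C$, the meaning of ``small $\epsilon$'', and the terms
$o(\epsilon)$ as $\epsilon\to0$ depend only on $F,a,b,\tau_*$. In particular
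\emph{they do not depend on $\tau$}. Sections \ref{frames} and \ref{straight}
use only that $a$ is thin and $b>b_1$ is broad, and we will also apply them to
one nearby pair.

\subsection{Frames and windows}\label{frames}

A \emph{frame} $(I,p_0,P)$ consists of a grid interval
$I=[t_I,t_I+\delta^\tau)$, a reference curve $p_0$ with first coordinate
$y_0(t)$, and a smooth function $P(t,y)$ whose derivatives of each order are
$O^*(1)$. Write $u$ for a value of $\dot y$. The coordinates of the frame are
\[
 T=\frac{t-t_I}{\delta^\tau},\quad Y=\frac{y-y_0(t)}{\delta^{b+\tau}},\quad
 U=\frac{u-\dot y_0(t)}{\delta^b},\quad Z=\frac{z-P(t,y)}{\delta^a}.
\]
Its \emph{box} is the region $|T|,|Y|,|U|\la1$. For a polynomial in these
variables, $\|\cdot\|$ is the largest absolute value of a coefficient. Up to
factors $\approx1$, it is the sup norm on the box, and it controls all
derivatives there.

Let $\zeta(t,y,u)=(t,(y,P),(u,P_t+uP_y))$, which is a position and velocity
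tangent to the graph of $P$. The \emph{defect} of the frame is
\[
 g(T,Y,U)=\delta^{2\tau-a}\big(G_2(\zeta)-P_yG_1(\zeta)-P_{tt}-2uP_{ty}-u^2P_{yy}\big).
\]
Along a curve with $|p-p_0|\la\delta^b$, differentiation in $T$ gives $Y'=U$ and
\begin{equation}\label{ode}
 Y''=O^*(\delta^\tau),\qquad
 Z''=g(T,Y,Y')+O^*\big(\delta^\tau(|Z|+|Z'|)\big).
\end{equation}
Indeed, with $w=z-P(t,y)$, the point $(t,x,\dot x)$ differs from
$\zeta(t,y,\dot y)$ by $O(|w|+|\dot w|)$.

\begin{definition}
An $(a,b,\tau)$-\emph{window} of excess $n\in[0,a-\omega]$ is a variable $S$
whose values are frames with $I=[t]_\tau$, such that:
\begin{enumerate}
\item[(W1)] $S$ is determined by $(p,I)$, and also by $([x]_a,[\xi]_b,t)$;
\item[(W2)] $|p-p_0|\la\delta^b$, and $|Y|\la1$, $|Z|\la\delta^{-n}$ along
$\ell_p$ throughout $I$.
\end{enumerate}
It is \emph{flat} if $\|g\|\la1$. A \emph{slab} is a flat window of excess $0$.
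\end{definition}

If $S$ is a slab, then $(S,[y]_a,t)$ and $([x]_a,[\xi]_b,t)$ determine each
other. Lemma \ref{fill}(a) therefore gives
\begin{equation}\label{count}
 H([y]_a|S,t)=a-\omega,\qquad F(a,b)=H(S|t)+a-\omega .
\end{equation}

Put $\cL=\partial_T+U\partial_Y$. In a window, replace $P$ by another admissible
function $P+\delta^aQ(T,Y)$. The new defect $g_Q$ satisfies
\begin{equation}\label{change}
 \|g_Q-g+\cL^2Q\|\la\delta^\tau(1+\|Q\|).
\end{equation}
To see this, note first that $\zeta$ moves by $O^*(\delta^{a-\tau}\|Q\|)$, which
contributes $O^*(\delta^\tau\|Q\|)$. The remaining change is minus the second
$T$-derivative of $Q$ along a path with $\ddot y=G_1(\zeta)$. By (W2), on the
box $\zeta$ is within $O^*(\delta^b)$ of the position and velocity of $p_0$. So
this path has $Y''=O^*(\delta^\tau)$, and \eqref{change} follows.

Define
\[
 \cW g=g_Y-\tfrac12\cL g_U,\qquad \cD g=g_{UUU}.
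\]
Both operators annihilate $\cL^2Q$. Moving $p_0$ by $O^*(\delta^b)$ translates
$Y$ by a function of $T$ with second derivative $O^*(\delta^\tau)$. So it changes
$\cL$ by $O^*(\delta^\tau)\partial_U$, and $\cW g$ by $O^*(\delta^\tau\|g\|)$.

\begin{lemma}[Bending]\label{bend}
In any window there is an admissible $Q$ with $\|Q\|\la\|g\|$ and
\[
 \|g_Q\|\la\|\cW g\|+\|\cD g\|+\delta^\tau(1+\|g\|).
\]
\end{lemma}

\begin{proof}
Define $Q$, vanishing to second order at the origin, by
\[
 Q_{TT}=g(T,Y,0),\quad Q_{TY}(0,Y)=\tfrac12g_U(0,Y,0),\quad
 Q_{YY}(0,Y)=\tfrac12g_{UU}(0,Y,0).
\]
The coefficient of $T^iY^jU^l$ in $g$ is
$O^*(\delta^{(2+i+j)\tau+(j+l)b-a})$. Hence that of $T^iY^j$ in $\delta^aQ$ is
$O^*(\delta^{(i+j)\tau+jb})$. So $\delta^aQ$ has derivatives $O^*(1)$ in
$(t,y)$, and $Q$ is admissible.

If $\cD g=0$, write $g=g_0+2g_1U+g_2U^2$. Then
$\cW g=(g_{0,Y}-g_{1,T})+U(g_{1,Y}-g_{2,T})$. If this vanishes too, then
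$g_0,g_1,g_2$ are the second derivatives of one polynomial, and $g=\cL^2Q$. Thus
the linear map $g\mapsto g-\cL^2Q$ vanishes on the common kernel of $\cW$ and
$\cD$. As the degree is bounded, $\|g-\cL^2Q\|\lesssim\|\cW g\|+\|\cD g\|$. Now
use \eqref{change}.
\end{proof}

\begin{lemma}[Polynomials are large at typical points]\label{remez}
Let $\pi$ be a variable whose values are polynomials of bounded degree.
\begin{enumerate}
\item[(a)] Suppose that $\pi$ is a function of $V$, that $|s|\la1$, and that
$H([s]_\sigma|V)>0$ for all $\sigma>0$. Then $|\pi(s)|\ga\|\pi\|$ on a refinement.
\item[(b)] If $\pi$ is a function of a slab $S$, then
$|\pi(T,Y,U)|\ga\|\pi\|$ on a refinement.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), pigeonhole the ratio $|\pi(s)|/\|\pi\|$. If it is at most a positive
power of $\delta$, then $s$ is within a positive power of $\delta$ of a root of
$\pi$, contrary to the hypothesis.

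For (b), substitute one variable at a time, applying (a) to a coefficient
polynomial of largest norm. For $T$ take $V=S$. For $Y$ take $V=(S,t)$ and use
\eqref{count}. For $U$ take $V=(S,t,[x]_1)$ and use (W1) and broadness. In this
last step we replace $Y$ by its value at the center of $[x]_1$, at the harmless
cost $O^*(\delta^{1-\omega}\|\pi\|)$.
\end{proof}

\subsection{From flat windows to slabs}\label{straight}

\begin{proposition}\label{toslab}
Let $S$ be a flat $(a,b,\tau)$-window of excess $n\le\tau$. After refinement
there is an $(a,b,\tau)$-slab. Its frames are obtained from those of $S$ by
replacing $P$ with $P+\delta^aQ$, where $Q$ is affine and $\|Q\|\la\delta^{-n}$.
\end{proposition}

\begin{proof}
Assume $n>0$. By \eqref{ode}, the curve $(Y,\delta^nZ)$ is within
$O^*(\delta^n)$ in $C^1$ of an affine map $\Lambda$, which depends on $(p,S)$.
Apply Lemma \ref{fac}(b) with $V=S$. Since $\omega+n\le a$, the cube $q$ is
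determined by $(S,[x]_a,t)$. Hence $(S,K)$ satisfies (W1).

\step{The set $K$ is wide.} Project $K$ to the plane $T=0$ along one of its
lines $\Lambda_0$. The image $K'$ is convex, has area $\approx\delta^k$, and
contains a disc of radius $\delta^n$. It also contains
$\Lambda(T)-\Lambda_0(T)$ for $0\le T\le1$. If its extent in $Y$ were at most a
positive power of $\delta$, then $(S,K)$ would determine $[U]_\sigma$ for some
$\sigma>0$, contradicting broadness. So, after refinement, this extent is
$\approx1$. It follows that $0\le k\le n$, and that $K'$ lies within
$O^*(\delta^k)$ of a line of slope $O^*(1)$. Therefore
$|Z-Q(T,Y)|\la\delta^{k-n}$ throughout $I$, for an affine $Q$ that depends on
$(S,K)$ and has $\|Q\|\la\delta^{-n}$. This $Q$ is admissible because
$a-n\ge\omega$, and $\|g_Q\|\la1$ by \eqref{change}. It remains to show that
$k=n$.

\step{The set $K$ is not thick.} Put $c=a-(n-k)$. By \eqref{indep},
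$H(q|S,K,t)=2n-k$. Lemma \ref{fill}(a), with $\tau+n$ for $\tau$ and
$V=(S,K,q)$, gives $H([y]_a|S,K,q,t)\ge a-\omega-n$. Adding these,
\[
 H([x]_a|S,K,t)\ge(a-\omega)+(a-c).
\]
The bound on $Z-Q$ gives $H([x]_c|S,K,t)\le c-\omega$. Since $S$ determines
$[\xi]_b$, we get $H([x]_a|[x]_c,[\xi]_b,t)\ge2(a-c)$. As $a$ is thin, $c=a$.
\end{proof}

\subsection{Comparing slabs along a curve}

\begin{lemma}[Extension]\label{ext}
Let $S$ be an $(a,b,\tau)$-slab and let $\epsilon>0$ be small. After refinement
there is an $(a,b,\tau-\epsilon)$-window $\tilde S$ of excess $C\epsilon$ that is
determined by $S$. Each of its frames $(\tilde I,\tilde p_0,\tilde P)$ is
obtained from a frame of $S$ by enlarging the time interval. Moreover, on the
box of $\tilde S$, the function $P$ of $S$ satisfies
$|P-\tilde P|\la\delta^{a-C\epsilon}$.
\end{lemma}

\begin{proof}
Put $R=\delta^{-\epsilon}$ and work on $\Omega^2_{\tau-\epsilon}$. Let
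$S_i=S(p,t_i)$, with function $P_i$. In the coordinates of $S_1$, write
$P_0=P_1+\delta^aQ$. Refine so that either $\|Q\|\la R^d$, or
$\|Q\|\approx\delta^{-\sigma}$ with $\sigma>d\epsilon$. We first show that
$\sigma\le C\epsilon$ in the second case.

\step{The two slabs cross transversally.} By polynomial extrapolation, the
defect of $P_0$ is $O^*(R^d)$ on the box of $S_1$, and $|Q|\la R^d$ along
$\ell_p$. By \eqref{change}, $\|\cL^2Q\|\la R^d+\delta^\tau\|Q\|$. The kernel of
$\cL^2$ consists of the affine functions, so $Q$ is affine up to a term smaller
than $\|Q\|$ by a power of $\delta$. It is also that small along $\ell_p$, which
is nearly a line in the $(T,Y)$ plane. Hence $|Q_Y|\approx\delta^{-\sigma}$
throughout the box. In particular $\sigma\le a-\omega$, since $P_0-P_1$ has
derivatives $O^*(1)$.

\step{Counting slabs.} Write $y=y(t_1)$ and $J=[y]_\omega$. Let
\[
 V=\big(t_1,[\xi]_b,J,[P_1(t_1,\cdot)|_J]_{a-\sigma}\big).
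\]
Then $(S_0,t_1,J)$ determines $V$, and $H(J|S_0,t_1)\le\epsilon$. Given
$(S_0,S_1,t_1)$, the bound $|Q|\la R^d$ locates $Y$ to within
$O^*(\delta^\sigma R^d)$. By \eqref{count} and Lemma \ref{fill}(b),
\[
 a-\omega\le H([y]_a|S_0,t_1)\le\epsilon+H(S_1|V)+(a-\omega-\sigma+d\epsilon).
\]
On the other hand, $(S_1,t_1)$ determines $V$, and
$F(a-\sigma,b)\le H(V|t_1)+a-\sigma-\omega$. With \eqref{count}, this gives
\[
 H(S_1|V)=H(S_1|t_1)-H(V|t_1)\le\sigma-\Theta_b(a-\sigma,a).
\]
So $\Theta_b(a-\sigma,a)\le(d+1)\epsilon$. Since $\partial_aF(a,b)<2$, we have
$\Theta_b(a-\sigma,a)\ge C^{-1}\min(\sigma,C^{-1})$. Hence $\sigma\le C\epsilon$.

\step{The window.} For each $p$ and each grid interval $\tilde I$ of length
$\delta^{\tau-\epsilon}$, choose the $t_0\in\tilde I$ with the most surviving
partners $t_1$. Keep those points $(p,t_1)$; they form a refinement of $\Omega$.
Label $(p,\tilde I)$ by
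\[
 \tilde I,\qquad[\xi]_b,\qquad[x(t_{\tilde I})]_{\omega-\epsilon},\qquad
 [P_0]_{a-C\epsilon},
\]
where the last entry is taken on the box in $(t,y)$ specified by the first
three. By extrapolation, $|P_0-P_1|\la\delta^{a-C\epsilon}$ on this box, after
increasing $C$. So $S_1$ determines the label. For each label choose one
representative $(p,\tilde I)$, and let $\tilde S$ be its frame $S_0$ with the
interval enlarged to $\tilde I$. Then (W1) holds by construction, and (W2) holds
by extrapolation.
\end{proof}

The next lemma shows that the nearly parallel curves in a slab almost fill it.

\begin{lemma}[Parallel curves]\label{par}
Let $S$ be an $(a,b,\tau)$-slab, and let $b'=b+\epsilon$ be broad, with
$\epsilon>0$ small. Then $H([y]_a|S,[\xi]_{b'},t)\ge a-\omega-o(\epsilon)$.
\end{lemma}

\begin{proof}
Take $\tilde S$ from Lemma \ref{ext}, and put $a'=a-C\epsilon$ and
$V=(\tilde S,[y]_\omega,t)$. Apply Lemma \ref{fill}(a) with $b'$ and
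$\tau-\epsilon$ to the variable
$(\tilde S,[\xi]_{b'},[x(t_{\tilde I})]_\omega)$. Together with $t$, this
variable determines $V$. Hence
\[
 H([y]_a|V,[\xi]_{b'})\ge a-\omega\ge H([y]_a|V),
\]
so $[y]_a$ and $[\xi]_{b'}$ are independent given $V$. Now $(S,t)$ determines
$V$, while $(V,[y]_a)$ determines $[x]_{a'}$ and $[\xi]_b$. Therefore
\[
 H([\xi]_{b'}|S,t)\le H([\xi]_{b'}|V)=H([\xi]_{b'}|V,[y]_a)\le F(a',b')-F(a',b).
\]
Also $H([\xi]_{b'}|S,t,[y]_a)=F(a,b')-F(a,b)$. Since $F$ is differentiable at
$(a,b)$, the two right sides differ by $o(\epsilon)$. So the mutual information
of $[y]_a$ and $[\xi]_{b'}$ given $(S,t)$ is $o(\epsilon)$, and \eqref{count}
finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{inc}}\label{s5}

It remains to prove Proposition \ref{key}. We first show that both obstructions
to bending are smaller, by a fixed power of $\delta$, than flatness alone
requires.

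\subsection{The Weyl obstruction}

\begin{proposition}\label{weyl}
There is $\kappa_1>0$, independent of $\tau$, such that every $(a,b,\tau)$-slab
$S$ satisfies $\|\cW g\|\la\delta^{\kappa_1}$ after refinement.
\end{proposition}

\begin{proof}
Choose a small $\epsilon$ with $b+\epsilon$ broad. Put $\rho=\epsilon/C_1$ and
$R=\delta^{-\rho}$, where $C_1$ is a large constant. Take $\tilde S$ from Lemma
\ref{ext} with parameter $\rho$. We use the coordinates of $\tilde S$, but
normalized with $\tau$ instead of $\tau-\rho$. Thus $0\le T\le R$ and
$|Y|\la R$. Let $\tilde g$ be the defect of $\tilde P$ in these coordinates. Then
$\|\tilde g\|\la R^C$, and $|Z|,|Z'|\la R^C$ along $\ell_p$. We choose $C_1$ so
that every error $\delta^\epsilon R^C$ below is at most $1$, and we may assume
$\epsilon\le\tau/2$.

Work on $\Omega^3_{\tau-\rho}$, and let $T_i$ correspond to $t_i$. The surface of
$S_0=S(p,t_0)$ is a graph $Z=Q(T,Y)$ with $\|Q\|\la R^C$. Since $S_0$ is a slab,
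(W2) and \eqref{change} show that, at time $T_0$ on $\ell_p$,
\begin{equation}\label{init}
 Z=Q+O^*(1),\quad Z'=\cL Q+O^*(1),\quad
 \partial_Y\cL Q=\tfrac12\partial_U\cL^2Q=\tfrac12\tilde g_U+O^*(1).
\end{equation}

\step{Step 1: Parallel curves sweep out a filled surface.} Fix $i\in\{1,2\}$ and
let
\[
 V_0=(\tilde S,S_0,[\xi]_{b+\epsilon},t_0,t_i).
\]
By \eqref{bilip} and \eqref{ode}, there is a number $U_*$, depending on $V_0$,
with $|Y'-U_*|\la\delta^\epsilon$ on $[0,R]$. In particular $V_0$ determines
$[y(t_i)]_\omega$. For a real number $Y$ put $\gamma(s)=(s,Y+(s-T_i)U_*,U_*)$
and
\[
 h_i(Y)=Q(\gamma(T_0))+(T_i-T_0)\cL Q(\gamma(T_0))
 +\int_{T_0}^{T_i}(T_i-s)\tilde g(\gamma(s))\,ds .
\]
Integrating \eqref{ode} and using \eqref{init}, we find
$Z(T_i)=h_i(Y(T_i))+O^*(R)$. So at time $t_i$,
\[
 |z-f(y)|\la\delta^{a-\rho},\qquad f:=\tilde P(t_i,\cdot)+\delta^ah_i .
\]
Here $|f'|\la1+\delta^{a-\omega}R^C\la1$. By Lemmas \ref{par} and \ref{fill}(b),
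$H([y(t_i)]_a|V_0)\ge a-\omega-o(\epsilon)$.

\step{Step 2: Its slope hardly depends on $t_0$.} Apply Lemma \ref{rigid} at
scale $a-\rho$ with $\iota=o(\epsilon)$. We obtain $c$ with
$\Theta_b(c,a-\rho)=o(\epsilon)$. Since $F$ is differentiable at $(a,b)$ with
$\partial_aF<2$, and $\Theta_b$ is nonnegative and additive, this forces
$c\ge a-\rho-o(\epsilon)$. Thus $H([f]_{a-\rho}|p,t_i)=o(\epsilon)$. So the slope
$\nu_i=h_i'(Y(T_i))$, rounded to a multiple of $R$, has entropy $o(\epsilon)$
given $(p,\tilde S,t_i)$.

\step{Step 3: Computing the slope.} We evaluate all functions along the tangent
line to $Y(\cdot)$ at $T=0$, which depends only on $(p,\tilde S)$. Replacing
$\gamma$ by this line costs $O^*(1)$. Let $w(s)$ be the value of $\cW\tilde g$ on
it. Substitute $\tilde g_Y=\cW\tilde g+\frac12\cL\tilde g_U$ in the formula for
$h_i'$ and integrate by parts. By \eqref{init}, the boundary term cancels
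$(T_i-T_0)\partial_Y\cL Q$ up to $O^*(R)$, leaving
\[
 \nu_i=Q_Y(T_0)+\frac12\int_{T_0}^{T_i}\tilde g_U\,ds
 +\int_{T_0}^{T_i}(T_i-s)w(s)\,ds+O^*(R).
\]
Consequently
\[
 \nu_1-\nu_2=\Phi-(T_1-T_2)\int_0^{T_0}w(s)\,ds+O^*(R),
\]
where $\Phi$ is a function of $V=(p,\tilde S,t_1,t_2)$. After refinement
$|T_1-T_2|\approx R$. By Step 2, the integer part of $\int_0^{T_0}w$ has entropy
$o(\epsilon)$ given $V$.

Suppose that $\sup_{[0,R]}|w|\ge R^{-1/2}$ on a refinement. Then the polynomial
$\int_0^Tw$ oscillates by $\gtrsim R^{1/2}$ on $[0,R]$. Its integer part
therefore confines $T_0/R$ to boundedly many intervals of length
$O(R^{-1/(2d+2)})$. But $t_0$ is uniformly distributed given $V$, so
$\rho/(2d+2)\le o(\epsilon)$. This is false for small $\epsilon$.

Hence $|w|\le R^{-1/2}$ after refinement. By \eqref{change}, the value of
$\cW g$ for $S_0$ at the point $(p,t_0)$ is $w(T_0)+O^*(\delta^\tau R^C)$. Project
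to $\Omega$ and apply Lemma \ref{remez}(b). This proves the proposition with
$\kappa_1=\rho/2$.
\end{proof}

\subsection{The Douglas obstruction}

\begin{proposition}\label{doug}
There is $\kappa_2>0$, independent of $\tau$, such that every $(a,b,\tau)$-slab
$S$ satisfies $\|\cD g\|\la\delta^{\kappa_2}$ after refinement.
\end{proposition}

\begin{proof}
By Proposition \ref{weyl} we may assume $\|\cW g\|\la\delta^{\kappa_1}$. Choose a
small $\epsilon\le\kappa_1/2$ with $b'=b+\epsilon$ broad. Since $a$ is a density
point, there is a thin $a'=a+n$ with $\frac52\epsilon\le n\le3\epsilon$.

\step{Step 1: Thinner slabs at a smaller angle.} Subdivide $S$ according to
$[\xi]_{b'}$ and $[x(t_I)]_{b'+\tau}$. Choose a reference curve in each class,
and keep $P$. This is an $(a',b',\tau)$-window of excess $n$. Let
$\hat Y,\hat U$ be its coordinates, and let $Y_1(T)$ describe the new reference
curve in the old coordinates. The new defect is
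\[
 \hat g=\delta^{-n}g(T,Y_1+\delta^\epsilon\hat Y,Y_1'+\delta^\epsilon\hat U).
\]
Thus $\|\hat g\|\la\delta^{-n}$, and
\[
 \|\cW\hat g\|\la\delta^{-n}(\delta^{\epsilon+\kappa_1}+\delta^\tau)\la1,
 \qquad\|\cD\hat g\|\la\delta^{3\epsilon-n}\le1 .
\]
Lemma \ref{bend} and Proposition \ref{toslab} give an $(a',b',\tau)$-slab $S'$
with function $P'=P+\delta^{a'}Q$, where $\|Q\|\la\delta^{-n}$. By
\eqref{change}, $\|\hat g-\cL^2Q\|\la1$. Differentiating twice in $\hat U$, we
find that at the point $(p,t)$
\begin{equation}\label{hess}
 g_{UU}(T,Y,U)=2\delta^{n-2\epsilon}Q_{\hat Y\hat Y}+O^*(\delta^{\epsilon/2}).
\end{equation}

\step{Step 2: Their curvature does not depend on the direction.} Apply Lemma
\ref{rigid} at scale $a'$, with $V_0=(S',t)$ and $f=P'(t,\cdot)$ on
$[y]_{b'+\tau}$. We use the \emph{original} $b$ in that lemma, and
\eqref{count} for $S'$ allows $\iota=0$. Since $a'$ is thin, $c=a'$. Hence
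$([x]_1,[\xi]_b,t)$ determines $[f]_{a'}$. It also determines $S$, and therefore
$Q_{\hat Y\hat Y}$ up to $O^*(1)$. By \eqref{hess}, it determines
$\nu$, the value of $g_{UU}(T,Y,U)$ rounded to a multiple of
$\delta^{\epsilon/2}$.

Apply Lemma \ref{remez}(a) with $s=U$ and $V=(S,t,[x]_1,\nu)$ to the polynomial
$g_{UU}(T,Y,\cdot)-\nu$, where $Y$ is taken at the center of $[x]_1$. This is
allowed because $b$ is broad. The polynomial has norm
$O^*(\delta^{\epsilon/2})$, so $|g_{UUU}(T,Y,U)|\la\delta^{\epsilon/2}$. Lemma
\ref{remez}(b) gives the proposition with $\kappa_2=\epsilon/2$.
\end{proof}

\subsection{Long slabs}

\begin{proof}[Proof of Proposition \ref{key}]\

\step{Step 1: The first slab.} Take $\tau=\tau_0$. Group the points of $\Omega$
by $I=[t]_\tau$, $[\xi]_b$ and $[x(t_I)]_\omega$. Choose a curve $p_0$ in each
group, and let $P(t,y)$ be its $z$-coordinate at time $t$. This is a window of
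excess $a-\omega=\tau_0/2$. It is flat, because
$\|g\|\la\delta^{b+2\tau_0-a}\le1$. Proposition \ref{toslab} gives an
$(a,b,\tau_0)$-slab.

\step{Step 2: Lengthening a slab.} Suppose that we have an $(a,b,\tau)$-slab
with $\tau>\tau_*$. By Propositions \ref{weyl} and \ref{doug}, we may assume
$\|\cW g\|+\|\cD g\|\la\delta^\kappa$, where $\kappa=\min(\kappa_1,\kappa_2)$.
Apply Lemma \ref{ext} with a small $\epsilon\le\kappa/(d+3)$. The defect
$\tilde g$ of $\tilde S$ is obtained from the defect of a frame of $S$ by
translating $T$, dilating $T$ and $Y$ by $\delta^{-\epsilon}$, and multiplying by
$\delta^{-2\epsilon}$. So
\[
 \|\tilde g\|\la\delta^{-(d+2)\epsilon},\qquad
 \|\cW\tilde g\|+\|\cD\tilde g\|\la\delta^{\kappa-(d+3)\epsilon}\le1 .
\]
Lemma \ref{bend} turns $\tilde S$ into a flat window of excess $C\epsilon$.
Proposition \ref{toslab} then gives an $(a,b,\tau-\epsilon)$-slab. The step
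$\epsilon$ does not depend on $\tau$. After boundedly many steps we therefore
have a slab $S$ with $\tau_*/2\le\tau\le\tau_*$. We discard the two end
intervals of $I_0$, so that $I\subset I_0$.

\step{Step 3: Applying incompressibility.} Let $\pi(t,y,u)\in\R^4$ be the
parameter of the curve with position and velocity $\zeta(t,y,u)$. Its derivatives
are $O^*(1)$. At a point $(p,t)$ of $\Omega$ we have
$|\pi(t,y,\dot y)-p|\la\delta^{a-\tau}$. Put $e_1=\pi_y$ and $e_2=\pi_u$.

For $(t,y,u)$ in the box, the curve $\pi(t,y,u)$ has $Z=Z'=0$ at time $t$. By
flatness and \eqref{ode}, it has $|Z|\la1$ throughout $I$. So for $t'\in I$, its
vertical distance at time $t'$ from the graph of $P$ is a function of $(y,u)$ of
size $O^*(\delta^a)$ on the box. This function has gradient
$O^*(\delta^{a-\omega})$. Subtracting $P$ from $z$ preserves Jacobians, so
\[
 \sup_{t'\in I}|\Jac_p(e_1,e_2;t')|\la\delta^{a-b-\tau}.
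\]
If $\cM$ is not open, refine so that it is cut out near $L$ by one submersion
$\Phi$. Then $|\Phi\circ\pi|\la\delta^{a-\tau}$ at the points of $\Omega$, and
hence on the whole box by Lemma \ref{remez}(b). Differentiating, we see that
$e_1,e_2$ lie within $O^*(\delta^{a-b-2\tau})$ of $T_p\cM$. In either case,
Condition \ref{cond} gives
\begin{equation}\label{jac}
 |\det(d\xi\,e_1,d\xi\,e_2)|\la\delta^{a-b-(N+2)\tau}
\end{equation}
at the points of $\Omega$. By Lemma \ref{remez}(b), this too holds on the whole
box.

\step{Step 4: Counting directions.} Fix $(S,t)$, and let $\Xi(y,u)\in\R^2$ be
the direction of $\pi(t,y,u)$. By \eqref{bilip}, $|\Xi_u|\gtrsim1$. Since the
box is small, one component, say $\Xi_1$, has $|\partial_u\Xi_1|\gtrsim1$
throughout it. Follow a level curve of $\Xi_1$ from $(y,u)$ to the line
$y=y_0(t)$. Both $y$ and $u$ change by $O^*(\delta^\omega)$. By \eqref{jac},
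$\Xi_2$ changes by $O^*(\delta^{a-(N+1)\tau})$. So $\xi$ lies within this
distance of the curve $\Xi(y_0(t),\cdot)$, which has length $O^*(\delta^b)$. For
small $\tau_*$ it follows that $H([\xi]_a|S,t)\le a-b+(N+1)\tau$. By
\eqref{count},
\[
 H([\xi]_a)=H([\xi]_a|t)\le H(S|t)+a-b+(N+1)\tau\le F(a,b)+(N+2)\tau_* .
\]
Refinement has not changed either $F$ or $H([\xi]_a)$, and $\tau_*$ is
arbitrary. This proves Proposition \ref{key}, and with it Theorem \ref{inc}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

\subsection{From the estimate to Hausdorff dimension}\label{haus}

Let $\mathcal A\subset\mathcal K$ consist of $(\mathfrak c,N)$-incompressible
points whose directions have positive outer measure. Suppose that a set
containing $\ell_p$ for all $p\in\mathcal A$ has dimension less than
$3-2\epsilon$. Cover it by arbitrarily small dyadic cubes whose sides $r$ satisfy
$\sum r^{3-2\epsilon}\le1$. Let $E_k$ be the union of the cubes of side $2^{-k}$,
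so that $|E_k|\le2^{-2k\epsilon}$. Each $p\in\mathcal A$ has
$|\ell_p\cap E_k|\gtrsim k^{-2}$ for some $k$. For some $k$, the directions of
these $p$ have outer measure $\gtrsim k^{-2}$. Theorem \ref{inc} gives
$|E_k|\gtrsim2^{-k\epsilon}k^{-2M-2}$, which is impossible for large $k$. So the
set has dimension $3$.

\subsection{Verifying incompressibility}\label{verify}

Take $\cM=\R^4$. Suppose that $X$ has finite type. By compactness, there is $N$
with $\sum_{j\le N}|\partial_t^j\Jac_p(e_1,e_2;t)|\gtrsim1$ for all $p,t$ and all
orthonormal $e_1,e_2$. Taylor's theorem gives
$\sup_I|\Jac_p(e_1,e_2;\cdot)|\gtrsim|I|^N$, which implies Condition \ref{cond}.
The same compactness argument shows that finite type is open, both in $X$ and in
$(p,t)$.

Under Bourgain's condition,
$\Psi(p,t)=\Psi(p,t_0)+m(t)\partial_t\Psi(p,t_0)$ with $m'\sim1$. For a plane
$dv=W\,d\xi$, the Jacobian is $\det\nabla_vX\cdot\det(W+\Psi)$. The second factor
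is a quadratic polynomial in $m$ whose leading coefficient is bounded away from
$0$, independently of $W$. So Condition \ref{cond} holds with $N=2$. With Section
\ref{haus}, this proves the first two assertions of Theorem \ref{main}.

\subsection{Finite type is dense}

Up to a nonvanishing factor, $\Jac_p$ is $f=\det(\alpha+\Psi\beta)$. Here
$\alpha$ and $\beta$ are the $2\times2$ matrices of $v$- and $\xi$-components of
$e_1,e_2$, and they have no common kernel. Suppose that $f$ vanishes to order at
least $3$ at some time. Then $\alpha+\Psi\beta\ne0$ there, since otherwise
$\beta$ is invertible and $f''=2\det\partial_t\Psi\det\beta\ne0$. So
$\alpha+\Psi\beta$ has rank one. Let $\eta$ span its kernel and let $\nu$ be
normal to its range. Then $\beta\eta\neq0$. The differential of $f^{(j)}$ with
respect to $\partial_t^j\Psi$ is a nonzero multiple of
$\langle\nu,(\cdot)\beta\eta\rangle$, which is nonzero even on symmetric
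matrices. Thus $f=f'=\dots=f^{(N)}=0$ are $N+1$ independent conditions on the
$N$-jet of $\Psi$. The planes spanned by $e_1,e_2$ form a manifold of dimension
$4$.

Replace $X$ by $X+\Pi(t)\xi$, where $\Pi$ is a small matrix polynomial of degree
at most $9$. This adds $(\nabla_vX)^{-1}\Pi$ to $\Psi$, so it moves the $9$-jet
freely at each $(p,t)$. There are $10$ conditions and only $4+5$ parameters for
the plane and the point $(p,t)$. Hence almost every small $\Pi$ gives finite type
everywhere.

For a phase, add $\frac12\langle\Pi(t)\xi,\xi\rangle$, with $\Pi$ symmetric of
degree at most $4$. This preserves translation invariance, fixes the curves with
$\xi=0$, and subtracts $\Pi$ from $\Psi$ along them. Since $5>4$, almost every
small $\Pi$ gives finite type at the origin.

\subsection{The phases satisfying \eqref{open}}

Put $\hat B=A^{-1}B$ and $\hat C=A^{-1}C$. After multiplication by $A^{-1}$, the
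vectors $\nabla_pX(0,t)e$ have the form
\[
 j(t)=j(0)+t\eta+t^2\hat B\eta+t^3\hat C\eta+O(t^4),
\]
where $e\mapsto(j(0),\eta)$ is a linear isomorphism. Suppose that two independent
ones have $\det(j_1,j_2)=O(t^4)$. After a change of basis, $j_1(0)=0$ and
$\eta:=j_1'(0)\ne0$. The coefficient of $t$ shows that $j_2(0)$ is a multiple of
$\eta$. This multiple is nonzero, since otherwise the coefficient of $t^2$ would
not vanish. Normalize so that $j_2(0)=\eta$. The coefficient of $t^2$ is now
$\det(\eta,j_2'(0)-\hat B\eta)$. Subtracting a multiple of $j_1$ from $j_2$, we
may thus assume $j_2'(0)=\hat B\eta$. The coefficient of $t^3$ is then
$\det(\eta,(\hat B^2-\hat C)\eta)$. So $\hat B^2-\hat C$ has a real eigenvector.
But its discriminant is
\[
 (B_{22}^2-B_{11}^2+C_{11}+C_{22})^2-4\big(B_{12}(B_{22}-B_{11})+C_{12}\big)^2,
\]
which is negative under \eqref{open}. So the phase has finite type at the origin,
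and Theorem \ref{main} is proved.\qed

\section{Proof of Theorem \ref{dich}}\label{s7}

\subsection{No compressible submanifold}

We use standard properties of globally subanalytic sets \cite{DM}. Every such
subset of $\cP$ is a finite union of subanalytic, analytic submanifolds $\cM$.
The points of $\cM$ that are compressible relative to $\cM$ form a subanalytic
set, since they are described by a first-order formula. By hypothesis this set
has empty interior in $\cM$, so it has smaller dimension. By induction on the
dimension, there are finitely many submanifolds such that each $p\in\cP$ lies in
one of them and is not compressible relative to it.

For fixed $p$, the functions $\Jac_p(e_1,e_2;\cdot)$ lie in a finite-dimensional
space of analytic functions. The compactness argument of Section \ref{verify}
shows that $\sup_I|f|\gtrsim|I|^N\sup_{I_0}|f|$ on this space, for some $N$. So
$p$ is $(\mathfrak c,N)$-incompressible for some $\mathfrak c$ and $N$. By
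countable subadditivity of outer measure, we may fix the submanifold, a compact
subset of it, and $(\mathfrak c,N)$. Section \ref{haus} then proves (1).

\subsection{A compressible submanifold}

Let $\cM$ be compressible. Then $\xi$ is a submersion on $\cM$, so $\cM$ has
local coordinates $(\xi,s)\in\R^2\times\R^m$ with $m\le2$. Let $j_W(t)$ be the
Jacobian of $X$ on the plane $ds=W\,d\xi$.

\step{Step 1: A rate of compression.} We claim that each point of $\cM$ has a
constant $C$ with the following property. For every $R\ge1$ there is $W$ with
\begin{equation}\label{rate}
 |W|\le CR,\qquad\sup_t|j_W(t)|\le C/R .
\end{equation}
If $m\le1$, then $j_W$ is affine in $W$, so the infimum $0$ is attained.

If $m=2$, take $s=v$. Up to a nonvanishing factor,
$j_W=\det W+\operatorname{tr}(\operatorname{adj}(\Psi)W)+\det\Psi$. Let
$\mathcal V$ be the affine space of those $W$ for which
$\operatorname{tr}(\operatorname{adj}(\Psi)W)+\det\Psi$ is constant in $t$, and
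let $k(W)$ be the constant value of $j_W$ on $\mathcal V$. Then $k$ is a
polynomial of degree at most $2$. By compressibility and finite dimensionality,
$\mathcal V$ is nonempty, and there are $W_i$ with $j_{W_i}\to0$ and
$\operatorname{dist}(W_i,\mathcal V)\to0$. The nearest points
$W_i'\in\mathcal V$ satisfy $k(W_i')=o(1+|W_i'|)$.

If $k$ has a zero, we are done. Otherwise $k$ has constant sign. Its quadratic
part cannot be definite, since then $|k|\gtrsim1+|W|^2$. So $k$ is constant on a
line $W_0+RW_1$ in $\mathcal V$. For large $R$, some entry of $W_0+RW_1$ has size
$\sim R$. Changing the diagonally opposite entry by $O(1/R)$, we can change the
determinant by exactly $-k$. The other terms of $j_W$ change by $O(1/R)$. This
proves \eqref{rate}.

The points for which a given $C$ works form a closed set. By Baire's theorem, one
$C$ works on a product $\Gamma_0=\Sigma\times\mathcal B$ of a closed square and a
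closed ball.

\step{Step 2: The construction.} We define nested compact sets $\Gamma_i$. Each
is a union, over the closed squares of a partition of $\Sigma$, of vertical
neighborhoods of graphs of affine maps $s_i$. We start with $s_0$ equal to the
center of $\mathcal B$. Given $\Gamma_i$, subdivide into squares of a very small
side $r$, and put $R=r^{-1/4}$ and $\delta=r^{3/2}$. On a square with center
$\xi_0$, set
\[
 s_{i+1}(\xi)=s_i(\xi_0)+W(\xi-\xi_0),
\]
where $W$ is given by \eqref{rate} at $(\xi_0,s_i(\xi_0))$. Let $\Gamma_{i+1}$
consist of the points with $|s-s_{i+1}(\xi)|\le\delta$ over each square. For
small $r$ we have $\Gamma_{i+1}\subset\Gamma_i$.

At each time $t$, the image under $X$ of the part of $\Gamma_{i+1}$ over one
square lies within $O(R^2r^2)=O(\delta)$ of a parallelogram of area $O(r^2/R)$
and diameter $O(Rr)$. It is therefore covered by
\[
 O\big(r^2R^{-1}\delta^{-2}+Rr\delta^{-1}\big)=O(r^{-3/4})
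\]
discs of radius $\delta$. Summing over the squares and over $\delta$-spaced
times, the curves of $\Gamma_{i+1}$ are covered by
$O(\delta^{-1}r^{-11/4})=O(\delta^{-17/6})$ balls of radius $\delta$. The union of
the curves of $\bigcap_i\Gamma_i$ is thus a compact set of dimension at most
$17/6$, and it contains a curve in every direction of $\Sigma$. This proves
(2).\qed

\end{document}
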